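# Almost global nonlinear damping in flowing plasma with strong sheared magnetic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonlinear two-dimensional ideal MHD equations in an infinite channel, near a sheared velocity and magnetic field that satisfy the Stern condition and may have critical points. We prove that a localized Gevrey perturbation of size $\epsilon$ stays smooth and small up to the time $\exp(\epsilon^{-\kappa})$. For smooth perturbations the lifespan exceeds every power of $1/\epsilon$. On this whole interval the vertical components decay algebraically, while the vorticity–current pair grows at least linearly in the mean. Depletion at the critical points persists to leading order.

## 1. Introduction

When the Alfvén speed varies across a magnetic field, waves on neighbouring field lines fall out of step. This phase mixing damps the transverse motion without dissipation [TG], and the small scales it creates are a proposed source of coronal heating [HP]. We show that the effect survives in the nonlinear ideal equations.

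### 1.1. The ideal MHD system near a shear

On $\Omega=\mathbb R\times[0,1]$ we study

$$
\begin{cases}
\partial_t\mathcal U+\mathcal U\cdot\nabla\mathcal U-\mathcal H\cdot\nabla\mathcal H+\nabla\mathcal P=0,\\
\partial_t\mathcal H+\mathcal U\cdot\nabla\mathcal H-\mathcal H\cdot\nabla\mathcal U=0,\\
\nabla\cdot\mathcal U=\nabla\cdot\mathcal H=0,\qquad \mathcal U_2=\mathcal H_2=0\ \text{ at } y=0,1.
\end{cases}\tag{1.1}
$$

Write $\mathcal U=u(y)e_1+U$, $\mathcal H=b(y)e_1+H$ and $Z_\pm=u\pm b$. The linearized system is

$$
(\partial_t+Z_\mp\partial_x)(U^L\pm H^L)+Z_\pm'(U^L_2\mp H_2^L)e_1+\nabla p=0.\tag{1.2}
$$

For (1.2), Ren and Zhao [RZ] proved damping when $u=0$ and $b$ is positive and monotone. Fields that change sign were studied in [ZZZ, RWZ], and monotone flows in a uniform field in [Li]. Our starting point is the work of Liu, Masmoudi, Zhai and Zhao [LMZZ]. On $\mathbb T^2$, under the Stern condition $|u|<b$ and for each fixed wave number, they obtained a space-time estimate for the vertical components and discovered depletion at the critical points of $Z_\pm$.

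Less is known for (1.1). Small localized perturbations of a uniform field at rest are global [BSS, CL, HXY, WZ], but they do not phase mix. For Couette flow in a uniform field on $\mathbb T\times\mathbb R$, Knobel [Kn] controlled Gevrey perturbations up to times of order $1/\epsilon$. With viscosity, a sheared field is globally stable [CHZ]. We know of no long-time nonlinear result for the ideal equilibria considered here.

**Notations.** A field is *solenoidal* if it is divergence free and tangent to the walls. Pressure gradients are $L^2$ fields orthogonal to the solenoidal ones. We write $\hat f(t,k,y)$ and $\tilde f(\tau,k,y)$ for the Fourier transforms in $x$ and in $(t,x)$, and $\partial=(\partial_t,\partial_x)$. Constants in $\lesssim$ may depend on the profiles and the fixed parameters, but not on $\epsilon$ or on time. Exponents denoted by $C$ are absolute.

### 1.2. Almost global stability, damping and depletion

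We make the following assumption throughout.

**(S)** $u,b\in C^\infty([0,1])$ and $|u|<b$. For each sign, the critical points of $Z_\pm$ are non-degenerate and have pairwise distinct critical values.

The initial perturbation is $(U,H)(0)=\epsilon(U_0,H_0)$, where $U_0,H_0\in C_c^\infty(\Omega)$ are solenoidal. They need not vanish on the walls. Fix $0<\delta<\frac12$.

**Theorem 1.1 (Almost global stability).** *Define $T_\epsilon$ in either of two ways.*

*(a) If $u,b,U_0,H_0$ lie in a Gevrey class, let $T_\epsilon=\exp(\epsilon^{-\kappa})$, where $\kappa>0$ is small depending only on $\delta$ and the Gevrey index.*

*(b) In general, let $T_\epsilon=\epsilon^{-M}$ with $M\ge1$ arbitrary.*

*For all small $\epsilon$, the solution of (1.1) is smooth on $[0,T_\epsilon]$, and there*

$$\|(U,H)(t)\|_{L^2}\lesssim\epsilon,\qquad \|(U,H)(t)\|_{L^\infty}\lesssim\epsilon\log^C(2+t).$$

*The magnetic field lines are graphs $x\mapsto y+\eta(t,x,y)$, labelled by $y\in[0,1]$. If $(U^L,H^L)$ solves (1.2) with data $(U_0,H_0)$, then*

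$$\big\|(U,H)(t,x,y+\eta)-\epsilon(U^L,H^L)(t,x,y)\big\|_{L^2_{x,y}}\lesssim\epsilon^{2-\delta}.$$

The next three theorems describe this solution for $0\le t\le T_\epsilon$.

**Theorem 1.2 (Nonlinear vertical damping).** *We have*

$$\|(U_2,H_2)(t)\|_{L^2}\lesssim\epsilon\langle t\rangle^{-1/2}\log^C(2+t).$$

*If $Z_+$ and $Z_-$ have no critical points, then also*

$$\|(U_2,H_2)(t)\|_{L^\infty}\lesssim\epsilon\langle t\rangle^{-1}\log^C(2+t).$$

**Theorem 1.3 (Depletion).** *If $y_0$ is a critical point of $Z_\pm$, then*

$$\big\|(\mathcal U_1\mp\mathcal H_1)\big(t,x,y_0+\eta(t,x,y_0)\big)-Z_\mp(y_0)\big\|_{L^2_x}\lesssim\epsilon\langle t\rangle^{-1/2}\log^C(2+t)+\epsilon^{2-\delta}.$$

**Theorem 1.4 (Growth of vorticity and current).** *Let $(U_0,H_0)\ne0$, $\omega=\operatorname{curl}U$ and $j=\operatorname{curl}H$. For $t\ge\epsilon^{-\delta}$,*

$$\Big(\frac1t\int_0^t\|(\omega,j)(s)\|_{L^2}^2\,ds\Big)^{1/2}\ge\epsilon^{1+\delta}\,t.$$

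**Remark 1.5.** Condition (S) is open and dense among smooth profiles with $|u|<b$. It requires neither monotonicity nor weak shear, and critical points may lie on the walls. By Theorem 1.4, all these equilibria are nonlinearly unstable in $H^1$.

**Remark 1.6.** We do not prove existence for all time, and we do not expect the $L^2$ rate in Theorem 1.2 to be optimal. Unlike [LMZZ], we take $x\in\mathbb R$, because the proof uses the separation of counter-propagating waves. Distinctness of the critical values is also an additional hypothesis. It enters through Lemma 3.2.

The natural barrier is the time $1/\epsilon$. A freely mixing wave $U_1-H_1=\epsilon f(x-Z_+(y)t,y)$ has gradient of size $\epsilon t$, and the vertical fields have size $\epsilon/t$. So nonlinear terms such as $U_2\partial_yU_1$ do not decay. Three observations take us past this barrier.

1. With the magnetic flux as vertical coordinate, (1.1) becomes a family of one-dimensional wave equations with null nonlinearities. The derivative $\partial_y$ appears only in the pressure and in a *linear* constraint.
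2. At each space-time frequency, the pressure gradient is bounded in $L^\infty_y$ by the forcing, with only a logarithmic singularity at the spectrum. This yields an accurate approximate solution without any regularity in $y$.
3. The null form estimates lose derivatives. At high frequency we replace them by conservation of wave action, which needs no decay of the coefficients.

Flux coordinates, the variational principle [Ne], the conserved energy [FR] and wave action [BG] are classical. The space-time Fourier treatment of null forms follows [KM, KT], and the use of the scaling field for decay follows Klainerman's vector field method; compare [JK].

| Equilibrium | Equations | Time range | Result | Reference |
|---|---|---|---|---|
| $u=0$, $b$ constant | nonlinear | global | stability | [BSS, WZ] |
| Stern, critical points allowed | linear | global | damping, depletion | [LMZZ] |
| $u=y$, $b$ constant | nonlinear | $\epsilon^{-1}$ | stability, growth | [Kn] |
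| Condition (S) | nonlinear | $\exp(\epsilon^{-\kappa})$ | stability, damping, depletion, growth | this paper |

### 1.3. Outline of the paper

Section 2 introduces flux coordinates and reduces the linear problem to a Sturmian equation, which is estimated in Section 3. Section 4 constructs the approximate solution, and Section 5 estimates the linearization around it. Theorem 1.1 is proved in Section 6 and the other theorems in Section 7. Appendix A contains the energy estimates.

## 2. Flux coordinates and the Sturmian equation

We use the standard local theory, obtained by energy estimates for $\mathcal U\pm\mathcal H$ (see [Se] for bounded domains; the flat channel is treated in the same way). Data in $H^\infty(\Omega)$ give a unique local solution with $U,H,\nabla\mathcal P\in C_t^\infty H^\infty$. It depends continuously on the data and satisfies

$$\tfrac{d}{dt}\|(U,H)\|_{H^n}\le C_n\big(1+\|(U,H)\|_{W^{1,\infty}}\big)\|(U,H)\|_{H^n},\qquad n\ge3.$$

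Thus it continues while its Lipschitz norm is bounded. On $[0,2]$, each of its Sobolev norms is $O(\epsilon)$.

The flux $\Phi(t,x,y)=\int_0^y\mathcal H_1\,dy'$ is annihilated by $\partial_t+(\mathcal U\pm\mathcal H)\cdot\nabla$ and equals $\int_0^1b$ on the upper wall. As long as $\mathcal H_1>0$, define $\eta$ by $\Phi(t,x,y+\eta)=\int_0^yb$. Put

$$\rho=1+\partial_y\eta,\qquad z^\pm=(\mathcal U\pm\mathcal H)(t,x,y+\eta),\qquad p=\mathcal P(t,x,y+\eta).$$

The two transport operators become $\mathcal D_\pm=\partial_t+z_1^\pm\partial_x$, and

$$\partial_t\rho+\partial_x(\rho z_1^\pm)=0,\qquad \rho(z_1^+-z_1^-)=2b,\qquad z_2^\pm=\mathcal D_\pm\eta.$$

We may therefore define a solenoidal field $\xi$, with $\xi_1(0,-\infty,y)=0$, by

$$\partial_x\xi_1=1-\rho,\qquad \partial_t\xi_1=\tfrac12\rho(z_1^++z_1^-)-u,\qquad \xi_2=\eta.$$

Let $D_\pm=\partial_t+Z_\pm(y)\partial_x$, $\Box=D_+D_-$, $w^\pm=D_\pm\xi$ and $w=(w^+,w^-)$. Then

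$$z^\pm=Z_\pm e_1+\mathsf Mw^\pm,\qquad \mathsf M=\begin{pmatrix}1/\rho&0\\ \partial_x\xi_2/\rho&1\end{pmatrix},\qquad \partial_x\xi=\frac{w^+-w^-}{2b}.\tag{2.1}$$

We regard $\rho=1-\partial_x\xi_1$ and $\mathsf M$ as functions of $(y,w)$.

We also use the label $a=x-\xi_1$. In the variables $(t,a,y)$ we have $\mathcal D_\pm=\partial_t+Z_\pm\partial_a$, and the position $X=(x,y+\eta)$ satisfies

$$\det\nabla_{a,y}X=1,\qquad \mathcal D_\pm X=z^\pm,\qquad \mathcal D_+\mathcal D_-X=-g,\qquad g:=(\nabla\mathcal P)(X).\tag{2.2}$$

**Lemma 2.1.** *Let $\ell(y,w)=\frac12(\rho\,\mathsf Mw^+\cdot\mathsf Mw^--w^+\cdot w^-)$. For $\alpha,\beta\in\{+,-\}$, let $n^\alpha=\partial\ell/\partial w^\alpha$ and $A^{\alpha\beta}=\partial n^\alpha/\partial w^\beta$. Then*

$$\Box\xi+\sum_\alpha D_\alpha n^\alpha(w)+\nabla p=0.\tag{2.3}$$

*The functions $n^\alpha=O(|w|^2)$ and $A^{\alpha\beta}=(A^{\beta\alpha})^T=O(|w|)$ are power series in $w$, convergent near $0$ uniformly in $y$. Every monomial of $n^\pm$ and of $A^{\pm\pm}$ contains a component of $w^\mp$.*

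*Proof.* Fix $y$. For any $\xi(t,x)$ with $\rho>0$, the chain rule gives

$$\tfrac12\,\mathcal D_+(X-ae_1)\cdot\mathcal D_-(X-ae_1)\,da\,dt=\big(\tfrac12w^+\cdot w^-+\ell\big)\,dx\,dt.$$

A compactly supported variation $\dot\xi$ induces $\dot X=\mathsf M\dot\xi$. By (2.2), the integral of the left side varies by $\int\rho\,\mathsf M^Tg\cdot\dot\xi\,dx\,dt$, and $\rho\,\mathsf M^Tg=\nabla p$. Varying the right side gives (2.3). The other assertions follow from the form of $\ell$. ∎

The initial value $w(0)$ is supported in a fixed compact set, is smooth in $(\epsilon,x,y)$, and vanishes at $\epsilon=0$. In case (a) it is Gevrey in these variables, since Gevrey classes are stable under composition and the implicit function theorem.

The linear part of (2.3) is

$$\Box\xi+\nabla p=N,\qquad \xi\ \text{solenoidal}.\tag{2.4}$$

When $N=0$, the energy $\int|\partial_t\xi|^2+(b^2-u^2)|\partial_x\xi|^2\sim\|w\|_{L^2}^2$ is conserved, and

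$$U^L\pm H^L=w^\pm-Z_\pm'\xi_2e_1\tag{2.5}$$

solves (1.2).

Let $\Sigma=\operatorname{Ran}Z_+\cup\operatorname{Ran}Z_-$ and $Q=(Z_+-c)(Z_--c)$. At wave number $k$ and phase speed $c\notin\Sigma$, (2.4) leads to $Qv+(ikq,q')=N$, where $v=(\psi',-ik\psi)$ and $\psi\in H_0^1(0,1)$. This is the Sturmian equation of [LMZZ]. We use its weak form, which also makes sense for $k=0$:

$$\int_0^1Q(\psi'\bar\phi'+k^2\psi\bar\phi)\,dy=\int_0^1(N_1\bar\phi'+ikN_2\bar\phi)\,dy\qquad\text{for all }\phi\in H_0^1.\tag{2.6}$$

The homogeneous solutions of (2.4) are given by the Dunford integral around $\Sigma$,

$$\hat w^\pm(t,k,y)=\frac1{2\pi i}\oint e^{-ikct}(c-Z_\pm)\,v\,dc.\tag{2.7}$$

Here $v$ solves (2.6) with $N=\hat w^-(0)+(Z_+-c)(\hat w^+(0)-\hat w^-(0))/2b$. The initial conditions follow from the expansion $v=-c^{-1}\widehat{\partial_x\xi}(0)+c^{-2}\widehat{\partial_t\xi}(0)+O(c^{-3})$ at infinity.

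## 3. Uniform estimates for the Sturmian equation

**Proposition 3.1.** *Let $k\in\mathbb R$, $c\notin\Sigma$ and $\lambda=\log(2+1/\operatorname{dist}(c,\Sigma))$. Then (2.6) has a unique solution, and*

$$\||Q|^{1/2}v\|_{L^2}\lesssim\lambda\,\||Q|^{-1/2}N\|_{L^2},\tag{3.1}$$

$$\|Qv\|_{L^\infty}\lesssim\lambda^5\langle k\rangle^4\|N\|_{L^\infty}.\tag{3.2}$$

*If $y_0$ is a critical point of $Z_\pm$, then*

$$|(Qv_1)(y_0)|\lesssim\lambda^7\langle k\rangle^5\,|c-Z_\pm(y_0)|^{1/2}\big(\|N\|_{L^\infty}+\|N_1'\|_{L^\infty}\big).\tag{3.3}$$

Put $c_*=1+10\max|Z_\pm|$. The two signs play symmetric roles, so we assume $\operatorname{Re}c\ge0$. Suppose first that $|c|\le2c_*$. Then $|Q|\sim|Z_+-c|$, because $Z_-<0$.

Let $y_*$ be a critical point of $Z_+$ whose value is nearest to $c$, and let $r=|c-Z_+(y_*)|^{1/2}$. If there is no critical point, take $y_*=0$ and $r=1$. Set $d(y)=r+|y-y_*|$.

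**Lemma 3.2.** *We have $|Q|\lesssim d^2$, $|Z_+'|\lesssim d$ and $\int_0^1d/|Q|\lesssim\lambda$. For $\psi\in H_0^1$,*

$$d\,|\psi|^2\lesssim\lambda\int_0^1|Q||\psi'|^2,\qquad d\,|\psi|\lesssim\lambda\|Q\psi'\|_{L^\infty}.\tag{3.4}$$

*Proof.* The first two bounds follow from Taylor's formula.

Next, $d\lesssim|Z_+'|+|Q|^{1/2}$. Near $y_*$ this holds by non-degeneracy. Near another critical point $|Q|\gtrsim1$, since the critical values are distinct. Elsewhere $|Z_+'|\gtrsim1$.

Where $|Z_+'|\ge|Q|^{1/2}$, it follows that $d/|Q|\lesssim|Z_+'|/|Z_+-c|$. On the complement, $d/|Q|\lesssim(|Z_+'|+\operatorname{dist}(c,\Sigma)^{1/2})^{-1}$. Both functions have integral $O(\lambda)$.

For $y\le y_*$, monotonicity of $d$ now gives $\int_0^y|Q|^{-1}\lesssim\lambda/d(y)$. Writing $\psi=\int_0^y\psi'$ proves (3.4). For $y\ge y_*$, integrate from $1$ instead. ∎

*Proof of Proposition 3.1.* By the Fredholm alternative it suffices to prove the estimates. If $|c|>2c_*$, divide $Q$ and $N$ by $c^2$, so that $|Q-1|\le\frac12$. Then $\phi=\psi$ gives (3.1), and Step 2 applies with $d=1$. So let $|c|\le2c_*$.

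*Step 1: proof of (3.1).* Write $I_v=\||Q|^{1/2}v\|_{L^2}$, $I_N=\||Q|^{-1/2}N\|_{L^2}$ and $\nu=|\operatorname{Im}c|$. As in [LMZZ], we use

$$\operatorname{Im}(\bar cQ)=(\operatorname{Im}c)(|c|^2+b^2-u^2).\tag{3.5}$$

With $\phi=\psi$, this gives $\nu\|v\|_{L^2}^2\lesssim I_vI_N$.

Let $\theta=\bar Q/|Q|$. Since $|\theta'|\le\nu\sum_\pm|Z_\pm'|/|Z_\pm-c|^2$, we have $\int|\theta'|\lesssim1$ and $|Q|^2|\theta'|\lesssim\nu d$. By (3.4),

$$\|Q\theta'\psi\|_{L^2}^2\lesssim\nu\lambda I_v^2.$$

Now take $\bar\phi=\theta\bar\psi$ and use $|Q|\gtrsim\nu$:

$$I_v^2\le I_vI_N+\int|Q\theta'\psi||\psi'|+\int|N_1\theta'\psi|\lesssim\lambda^{1/2}I_v(I_vI_N)^{1/2}+\lambda^{1/2}I_vI_N.$$

Hence $I_v\lesssim\lambda I_N$.

*Step 2: proof of (3.2).* For $k=0$ the solution has $Q\psi'=N_1+q_0$, where the constant $q_0$ is fixed by $\int\psi'=0$. For $N=(Q/|Q|,0)$, (3.1) gives $|q_0|\lesssim\lambda$. This means

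$$\int_0^1|Q|^{-1}\lesssim\lambda\Big|\int_0^1Q^{-1}\Big|.\tag{3.6}$$

Let $k\neq0$. At the cost of a factor $\langle k\rangle$, we subtract the gradient of $\int_0^yN_2$ and assume $N_2=0$. Normalize $\|N_1\|_{L^\infty}=1$.

Let $\psi_0$ be the solution with the same $N_1$ and $k=0$. By (3.6) and Lemma 3.2, $|Q\psi_0'|\lesssim\lambda$ and $|Q|^{1/2}|\psi_0|\lesssim\lambda^2$. The difference $\psi-\psi_0$ solves (2.6) with source $(0,ikQ\psi_0)$. So (3.1) gives $\||Q|^{1/2}\psi\|_{L^2}\lesssim\lambda^3$.

Since $(Q\psi'-N_1)'=k^2Q\psi$, the function $f=Q\psi'$ has oscillation $O(\langle k\rangle^2\lambda^3)$. From $\int f/Q=0$ and (3.6) we get $|f|\lesssim\langle k\rangle^2\lambda^4$. Lemma 3.2 then gives $|kQ\psi|\lesssim\langle k\rangle^3\lambda^5$.

*Step 3: proof of (3.3).* By (3.2) we may assume that $c$ is close to the critical value, so that $y_0=y_*$. The function $f=Qv_1$ has derivative $N_1'-ikN_2+ikQv_2$, which (3.2) controls. Since $\int f/Q=0$,

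$$|f(y_0)|\,\Big|\int Q^{-1}\Big|\le\|f'\|_{L^\infty}\int\frac d{|Q|}\lesssim\lambda\|f'\|_{L^\infty}.$$

Finally, $|\int Q^{-1}|\gtrsim\lambda^{-1}\int d^{-2}\gtrsim(\lambda r)^{-1}$ by (3.6). ∎

## 4. The approximate solution

### 4.1. Parameters and spaces

Write $T=T_\epsilon$, $\gamma=1/T$ and $L=\log T$. Let $B$ be a large absolute constant, fixed in Section 6.

- In case (a), let $\sigma>1$ be the Gevrey index and $0<s<1/\sigma$. Take $m_0(r)=e^{r^s}$ and $K=L^{2/s}$.
- In case (b), take $\sigma=2$, $K=\epsilon^{-\kappa}$ and $m_0(r)=(1+r)^n$, with $n$ large in terms of $B,M,\kappa$.

For small $\epsilon$ we have $K\le T$, $\epsilon^{-1}\le T$, and

$$m_0(r)\gtrsim(1+r)^B\ \ (r\ge0),\qquad m_0(r)\ge T^B(1+r)^B\ \ (r\ge K/2).\tag{4.1}$$

We write $f\lessapprox g$ for $f\lesssim(LK)^Cg$. We choose $\kappa$ so small that the finitely many factors $(LK)^C$ below are at most $\epsilon^{-\delta/4}$.

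For $\zeta=(\tau,k)$ put $|\zeta|=\max(|\tau|/c_*,|k|)$. Let $m(r)=(1+r)^3m_0(r)$ and $\mu(r)=\min(1,\gamma+|r|)$. For a function $f(t,x)$ and a real speed $c$, define

$$\|f\|_{[c]}=\sup_\zeta m(|\zeta|)\,\mu(\tau+kc)\,|\tilde f(\zeta)|,\qquad \|f\|_*=\sup_\zeta m(|\zeta|)\,|\tilde f(\zeta)|.$$

For $f(t,x,y)$ define, with essential suprema,

$$\|f\|_{\mathcal A^\pm}=\sup_y\|f(\cdot,y)\|_{[Z_\mp(y)]},\qquad \|f\|_{\mathcal A^0}=\sup_y\|f(\cdot,y)\|_*.$$

With $S=t\partial_t+x\partial_x$, let $\|f\|_{\mathcal A_S^\bullet}=\|f\|_{\mathcal A^\bullet}+\|Sf\|_{\mathcal A^\bullet}$. For a pair $w$, let $|||w|||=\sum_\pm\|w^\pm\|_{\mathcal A_S^\pm}$.

Fix an even function $\chi$ of Gevrey index $\sigma$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\chi_T=\chi(t/T)$. Let $P$ be the multiplier with symbol $\chi(2\tau/(c_*K))\chi(2k/K)$.

Since $\int\langle\zeta\rangle^{-3}\mu(\tau+kc)^{-1}d\tau\lesssim L\langle k\rangle^{-2}$, (4.1) gives, for $|I|\le B$,

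$$\sup_{t,y}\|\partial^If\|_{H^1_x}+T^B\sup_{t,y}\|\partial^I(1-P)f\|_{H_x^1}\lesssim L\|f\|_{\mathcal A^\pm}.\tag{4.2}$$

Let $\xi^L$ solve (2.4) with $N=0$ and the Cauchy data of $\xi$. Put $w^L=(D_+\xi^L,D_-\xi^L)$.

**Proposition 4.1.** *There is a real solenoidal field $\bar\xi$ on $\mathbb R\times\Omega$, with the Cauchy data of $\xi$, such that $\bar w^\pm=\chi_TD_\pm\bar\xi$ satisfies*

$$\Box\bar\xi+P\sum_\alpha D_\alpha n^\alpha(\bar w)+\nabla\bar p=0,\qquad |||\bar w|||\lessapprox\epsilon,\qquad |||\bar w-\chi_Tw^L|||\lessapprox\epsilon^2.$$

*The last difference has frequencies $|k|\le K$, and $\bar w$ depends continuously on the data.*

### 4.2. Bilinear and linear estimates

The next two lemmas hold for every $T\ge3$.

**Lemma 4.2.** *For real $|c|,|c'|\le c_*$,*

$$\|fg\|_{[c]}\lesssim L\|f\|_{[c]}\|g\|_{[c]},\qquad \|fg\|_*\lesssim\frac{L^2}{\gamma+|c-c'|}\|f\|_{[c]}\|g\|_{[c']}.$$

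*Proof.* If $\zeta=\zeta'+\zeta''$, then

$$m(|\zeta|)\lesssim m(|\zeta'|)m(|\zeta''|)\big(\langle\zeta'\rangle^{-3}+\langle\zeta''\rangle^{-3}\big).$$

The integral in $\zeta'$ of the last bracket against one factor $1/\mu$ is $O(L)$. The first estimate follows because $\mu$ is subadditive.

For the second, the region where one of the two factors $\mu$ equals $1$ contributes $O(L)$. On the rest, use $\tau'+k'c$ and $\tau''+k''c'$ as variables to get $O(L^2/|c-c'|)$. Alternatively, $\mu\ge\gamma$ gives $O(L/\gamma)$. ∎

**Lemma 4.3.** *Solutions of (2.4) satisfy*

$$|||\chi_Tw|||\lesssim L^C\Big(\sup_{k,y}\langle k\rangle^Cm(|k|)\big(|\hat w(0)|+|\partial_k\hat w(0)|\big)+\sum_{l\le C}\|\partial_x^lN\|_{\mathcal A_S^0}\Big).$$

*Proof.* Call $\varphi(t)=e^{\vartheta t/T}\chi_1(t/T)$ a cutoff if $\vartheta$ is bounded and $\chi_1$ is a fixed compactly supported function of Gevrey index $\sigma$. Then $m(|\tau|)|\tilde\varphi(\tau)|\lesssim T\langle T\tau\rangle^{-3}$. Since $\mu(r)\le(1+T|r-r'|)\mu(r')$, multiplication by $\varphi$ is bounded on each $\mathcal A^\bullet$. We first prove

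$$\|\varphi w^\pm\|_{\mathcal A^\pm}+\|\varphi\Box\xi\|_{\mathcal A^0}\lesssim L^C\Big(\sup_{k,y}\langle k\rangle^Cm(|k|)|\hat w(0)|+\sum_{l\le C}\|\partial_x^lN\|_{\mathcal A^0}\Big).\tag{4.3}$$

By uniqueness, we may multiply $N$ by a cutoff equal to $1$ on an interval containing $0$ and $\operatorname{supp}\varphi$.

*Step 1: $N=0$.* In (2.7), use the boundary of the rectangle

$$|\operatorname{Re}c|\le c_*,\qquad |\operatorname{Im}c|\le\min(1,\gamma/|k|).\tag{4.4}$$

There $\lambda\lesssim L+\log\langle k\rangle$, so $|Qv|\lesssim L^5\langle k\rangle^5\sup_y|\hat w(0)|$ by (3.2).

Put $\tau_c=\tau+k\operatorname{Re}c$. Since $|\zeta|\le|k|+|\tau_c|$, the time transform of $\varphi e^{-ikct}$ is $O(T\langle T\tau_c\rangle^{-3}m(|k|)/m(|\zeta|))$. On the contour $\gamma\le(\gamma+|k|)|Z_\mp-c|$, and hence

$$\mu(\tau+kZ_\mp)\lesssim\langle T\tau_c\rangle(\gamma+|k|)\,|Z_\mp-c|.$$

The integrands for $w^\pm$ and $\Box\xi$ are $Qv/(c-Z_\mp)$ and $-ikQv$. So (4.3) follows from $\oint(\gamma+|k|)T\langle T\tau_c\rangle^{-2}|dc|\lesssim1$.

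*Step 2: general $N$.* Let $\xi^r$ be the solution that vanishes for very negative times. Apply (3.2) with $c=-(\tau-i\gamma)/k$ to the transform of $e^{-\gamma t}\xi^r$. This bounds $e^{-\gamma t}\Box\xi^r$ in $\mathcal A^0$. Dividing by $\gamma+i(\tau+kZ_\mp)$ bounds $e^{-\gamma t}D_\pm\xi^r$ in $\mathcal A^\pm$. The same holds for $x$-derivatives. Now multiply by the cutoff $\varphi e^{\gamma t}$.

Since $m(|k|)|\hat f(0,k,y)|\lesssim L\langle k\rangle\|f\|_{\mathcal A^\pm}$, Step 1 applies to $\xi-\xi^r$. This proves (4.3).

*Step 3: the scaling field.* The field $\xi'=(S\xi_1-\xi_1,S\xi_2)$ is solenoidal, and

$$D_\pm\xi'=Sw^\pm+w_2^\pm e_2,\qquad \Box\xi'+\nabla Sp=SN+(N_1,\,2\Box\xi_2).$$

Apply (4.3) to $\xi'$. After inserting a cutoff, the source $\Box\xi_2$ is controlled by (4.3) for the $x$-derivatives of $\xi$. The term $(S\chi_T)w$ is also covered by (4.3). ∎

*Proof of Proposition 4.1.* Since $Z_+-Z_-=2b\gtrsim1$, Lemma 4.2 gives

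$$\|fg\|_{\mathcal A_S^\pm}\lesssim L^2\|f\|_{\mathcal A_S^\pm}\min\big(\|g\|_{\mathcal A_S^+},\|g\|_{\mathcal A_S^-}\big).\tag{4.5}$$

By Lemma 2.1, on the ball $|||w|||\le\epsilon^{1/2}$ we therefore have

$$\|n^\pm(w)-n^\pm(w')\|_{\mathcal A_S^\mp}\lesssim L^2\big(|||w|||+|||w'|||\big)\,|||w-w'|||.$$

On the support of $P$ we have $|\tau+kZ_\pm|\lesssim K\mu(\tau+kZ_\pm)$. Hence $\partial_x^lPD_\pm$ maps $\mathcal A_S^\mp$ to $\mathcal A_S^0$ with norm $O(K^{l+1})$. The data norm in Lemma 4.3 is $O(\epsilon)$. By that lemma, the equation for $\bar w$ is a contraction on the ball, and the fixed point has the stated properties. ∎

## 5. Wave action and the linearized estimate

Put $\bar A^{\alpha\beta}=PA^{\alpha\beta}(\bar w)$ and $\mathcal L=\Box+\sum_{\alpha,\beta}D_\alpha\bar A^{\alpha\beta}D_\beta$. The coefficients are real, satisfy $(\bar A^{\alpha\beta})^T=\bar A^{\beta\alpha}$, and have frequencies $|\zeta|\le K$. With $r_\pm=\tau+kZ_\pm$, Lemma 2.1 and (4.5) give

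$$\big|\widetilde{\bar A^{\pm\pm}}\big|\lessapprox\frac{\epsilon}{\mu(r_\pm)},\qquad \big|\widetilde{\bar A^{\pm\mp}}\big|\lessapprox\frac{\epsilon}{\mu(r_+)\mu(r_-)},\qquad \sup_y\big\|\widetilde{\bar A}\big\|_{L^1_\zeta}\lessapprox\epsilon.\tag{5.1}$$

**Proposition 5.1.** *Let $W$ be real and solenoidal, with $\partial^IW\in L^2([0,T]\times\Omega)$ for all $I$, and $W=\partial_tW=0$ at $t=0$. If $\mathcal LW+\nabla q=F$, then*

$$\|W\|_{L^2([0,T]\times\Omega)}\lesssim T^5\|F\|_{L^2([0,T]\times\Omega)}.$$

*The same estimate holds on $[0,T]\times\mathbb R$, uniformly in $y$, for the scalar equation $\mathcal L_{11}W=F$.*

We treat the vector case. In the scalar case there is no pressure, (3.1) is replaced by division by $Q$, and the proof is otherwise the same.

Extend $F$ by zero, and extend $W$ to all times by solving the equation. This is possible by frequency truncation in $x$ and the energy estimate with multiplier $\partial_tW$, since $\bar A$ is small and symmetric. As $\bar w$ has compact support in time, all $\partial^I\bar A$ lie in $L^1_tL^\infty$. So the energies of $W$ and $\partial_xW$ are bounded, and $V=e^{-\gamma t}W\in L^2_yH^2_{t,x}$. We use this fact only qualitatively.

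Let $s_\pm=r_\pm-i\gamma$ and $\mathcal K=\sum(D_\alpha+\gamma)\bar A^{\alpha\beta}(D_\beta+\gamma)$. After including the factor $e^{-\gamma t}$ in $F$ and $q$, we have

$$-s_+s_-\tilde V+\widetilde{\mathcal KV}+\widetilde{\nabla q}=\tilde F.\tag{5.2}$$

Let $\Pi_l$ be the projection onto $|\tau|\le lc_*K$. In this section, unlabelled norms are $L^2$ norms.

**Lemma 5.2 (Low frequencies).** $\ \|\langle\zeta\rangle\widetilde{\Pi_3V}\|\lesssim T^{-8}\|V\|+T^4\|F\|$.

*Proof.* Put $x_l=\||s_+s_-|^{1/2}\widetilde{\Pi_lV}\|$. We claim that

$$\||s_+s_-|^{-1/2}\widetilde{\Pi_l\mathcal KV}\|\lessapprox l\epsilon\,x_{l+1}.\tag{5.3}$$

We have $\Pi_l\mathcal K=\Pi_l\mathcal K\Pi_{l+1}$. Fix $y$ and use $(r_+,r_-)$ as coordinates. We must bound on $L^2$ the kernels

$$\big|\widetilde{\bar A^{\alpha\beta}}(\zeta-\zeta')\big|\ \Big|\frac{s_\alpha}{s_{-\alpha}}(\zeta)\Big|^{1/2}\Big|\frac{s_\beta}{s_{-\beta}}(\zeta')\Big|^{1/2}.$$

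Restricted to $|r-r'|\le2c_*K$, each of the one-dimensional kernels

$$k_1=\mu(r-r')^{-1},\qquad k_2=\mu(r-r')^{-1/2}\mu(r')^{-1/2},\qquad k_3=\mu(r)^{-1/2}\mu(r')^{-1/2}$$

has norm $\lessapprox1$. For $k_1$ this is Young's inequality. For $k_2$ and $k_3$, split into intervals of length $K$ and use the Hilbert–Schmidt norm.

If $\alpha\ne\beta$, (5.1) reduces the kernel to a tensor product of $k_1|s/s'|^{1/2}$ and its transpose, where $s=r-i\gamma$ and $s'=r'-i\gamma$. Since $|s|\le|s'|+|r-r'|$, this factor is $\lesssim k_1+K^{1/2}k_2$.

If $\alpha=\beta=+$, the identity $Z_+s_--Z_-s_+=2b(\tau-i\gamma)$ gives $|s_+/s_-|\lesssim lK/\mu(r_-)$ at both frequencies. So the kernel is $\lessapprox l\epsilon\,k_1(r_+,r_+')\,k_3(r_-,r_-')$. The case $\alpha=\beta=-$ is symmetric. This proves (5.3).

Let $l_*=\lceil20L\rceil$ and $c=-(\tau-i\gamma)/k$, so that $s_+s_-=k^2Q$. If $|\tau|\le l_*c_*K$, then either $|c|\le\frac12\operatorname{dist}(0,\Sigma)$ or $|\operatorname{Im}c|\gtrsim\gamma/(l_*K)$. In both cases $\lambda\lesssim L$. By (3.1), (5.2) and (5.3),

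$$x_l\le\tfrac12x_{l+1}+O(LT)\|F\|,\qquad l\le l_*.\tag{5.4}$$

For arbitrary $l$, split the strip $|\tau|\le lc_*K$ at $|k|=C_1lK$, with $C_1$ large. On the inner part, $|s_\pm|\lesssim lK$. On the outer part, $\lambda\lesssim1$ and $|s_+|\sim|s_-|$ at both $\zeta$ and $\zeta'$, so the $L^1$ bound in (5.1) suffices. Hence

$$x_l\le\tfrac12x_{l+1}+O(lK)\|V\|+O(T)\|F\|,\qquad l\ge1.$$

The sequence $x_l$ is bounded, so iteration gives $x_{l_*}\lesssim l_*K\|V\|+T\|F\|$. Iterating (5.4) then gives $x_3\lesssim T^{-10}\|V\|+T^2\|F\|$. Finally, $|s_\pm|\gtrsim T^{-2}\langle\zeta\rangle$ on the support of $\Pi_3$. ∎

**Lemma 5.3 (High frequencies).** *Let $V_h$ be the part of $V$ with $\tau>2c_*K$. Then*

$$\gamma\|V_h\|^2\lesssim\|F\|\|V\|+\|\langle\zeta\rangle\widetilde{\Pi_3V}\|^2.$$

*Proof.* Put $\mathcal E=\int\tau^{-1}|\zeta|^2|\tilde V_h|^2\gtrsim\|V_h\|^2$. Take the imaginary part of the Hermitian product of (5.2) with $\tilde\Psi=(1-i\gamma/\tau)\tilde V_h$. The field $\Psi$ is solenoidal, so the pressure drops out. By (3.5), the first term gives

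$$\gamma\int\frac{\tau^2+\gamma^2+k^2(b^2-u^2)}{\tau}\,|\tilde V_h|^2\gtrsim\gamma\mathcal E.$$

Next,

$$\langle\mathcal KV_h,\Psi\rangle=-\sum_{\alpha,\beta}\big\langle\bar A^{\alpha\beta}(D_\beta+\gamma)V_h,\,(D_\alpha-\gamma)\Psi\big\rangle.$$

Its leading part $-\sum\langle\bar A^{\alpha\beta}D_\beta V_h,D_\alpha V_h\rangle$ is real by symmetry. The remainder has kernel bounded by a multiple of

$$\gamma\,\big|\widetilde{\bar A}(\zeta-\zeta')\big|\,|\zeta||\zeta'|\,(1/\tau+1/\tau').$$

On its support $\tau\sim\tau'$. By (5.1) the remainder is $\lessapprox\epsilon\gamma\mathcal E$, and it is absorbed.

In $\langle\mathcal K(V-V_h),\Psi\rangle$, both time frequencies lie in $[c_*K,3c_*K]$. So this term is $O(\|\langle\zeta\rangle\widetilde{\Pi_3V}\|^2)$. ∎

*Proof of Proposition 5.1.* Since $V$ is real, $\|V\|^2\le2\|V_h\|^2+\|\Pi_3V\|^2$. The two lemmas give

$$\|V\|^2\lesssim T\|F\|\|V\|+T^{-15}\|V\|^2+T^9\|F\|^2.$$

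The result follows, because $e^{-\gamma t}\sim1$ on $[0,T]$. ∎

## 6. Almost global existence

Write $|f|_l=\|f(\cdot,\cdot,y)\|_{H^l([0,T]\times\mathbb R)}$, a function of $y$, and let $\|f\|_l$ be its $L^2_y$ norm. Sobolev and interpolation inequalities for these norms are uniform in $T$. Put $R=\xi-\bar\xi$ and $\Theta=\partial_y\xi_1$.

**Proposition 6.1.** *Suppose that the solution is smooth on $[0,T]$, that $\mathcal H_1>0$, and that*

$$\max_{|I|\le28}\|\partial^Iw\|_{L^\infty}\le\epsilon^{1/2},\qquad \sup_y|R|_0\le T^{-B/3},\qquad \sup_y|\partial\Theta|_{24}\le T^{33}.\tag{6.1}$$

*If $B$ is large and $\epsilon$ is small, then all three bounds hold with an extra factor $\frac12$.*

*Proof.* The exponents $C$ below do not depend on $B$.

*Step 1: the first bound.* By the chain rule and the constraint,

$$\partial_yX=\Theta\,\partial_aX+\rho e_2,\qquad \partial_yw^\pm=(D_\pm\Theta,\,-\partial_xw_1^\pm)+Z_\pm'\partial_x\xi.\tag{6.2}$$

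The first derivative here is taken at fixed $a$, and the second at fixed $x$. By (6.1) and (6.2), Lemma A.1 applies with $\Lambda\lesssim T^{34}$. Hence $\|w\|_{40}+\|\partial_yw\|_{24}\le T^C$. The trace inequality gives $\sup_y|w|_{32}\le T^C$. Together with (4.2) and $R(0)=0$, this yields

$$\sup_y|R|_{33}\le T^C.\tag{6.3}$$

Interpolating with (6.1), for large $B$ we obtain

$$\sup_y|R|_3\le T^{C-0.3B},\qquad \sup_y|R|_{31}\le T^{-B/100}.\tag{6.4}$$

On $[0,T]$ we have $w^\pm=\bar w^\pm+D_\pm R$. So (4.2) and (6.4) give $\|\partial^Iw\|_{L^\infty}\lessapprox\epsilon$ for $|I|\le28$.

*Step 2: the second bound.* With $q=p-\bar p$,

$$\Box R+\sum_\alpha D_\alpha\big(n^\alpha(w)-Pn^\alpha(\bar w)\big)+\nabla q=0.\tag{6.5}$$

Write this as $\mathcal LR+\nabla q=F$. Then $F$ is a sum of derivatives $D_\alpha$ of three kinds of terms: the quadratic Taylor remainder of $n^\alpha$ at $\bar w$, the term $(1-P)n^\alpha(\bar w)$, and $((1-P)A^{\alpha\beta}(\bar w))D_\beta R$. By (4.2) and (6.4),

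$$\sup_y|F|_0\lesssim\sup_y|R|_3^2+T^{1-B}\le T^{C-0.6B}.$$

Proposition 5.1 gives $\|R\|_0\le T^{C-0.6B}$. Interpolation with (6.3) gives $\|R\|_3\le T^{C-B/2}$.

From (6.5), $\|\nabla q\|_1\lesssim\|R\|_3+T^{1-B}$. Since $\partial_yR_2=-\partial_xR_1$ and $\partial_y\partial_xq=\partial_x\partial_yq$, it follows that

$$\sup_y\big(|R_2|_2+|\partial_xq|_0\big)\le T^{C-B/2}.$$

Now apply the scalar case of Proposition 5.1 to $\mathcal L_{11}R_1=F_1-\partial_xq-\mathcal L_{12}R_2$. We obtain $\sup_y|R|_0\le T^{C-B/2}\le\frac12T^{-B/3}$.

*Step 3: the third bound.* Fix $y$. Let $G$ denote any function with $|G|_{24}\lesssim T$. By (4.2) and Step 1, this includes every smooth function of $(y,w,\partial w,\partial^2w)$ that vanishes when the last three arguments do.

Put $\Theta_1=\Theta-\Theta|_{t=0}$. The subtracted function is smooth and bounded, and its $x$-derivative has compact support.

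Differentiate the first component of (2.3) in $y$. Eliminate $\partial_yp$ by the second component, and use (6.2). This gives

$$\Box\Theta_1+\sum_{\alpha,\beta}D_\alpha\big(A_{11}^{\alpha\beta}(w)D_\beta\Theta_1\big)=G.$$

By (4.2) and (6.4), $A(w)-\bar A$ and its first derivatives in $(t,x)$ are $O(T^{-B/100})$. Apply the scalar estimate to $(1-\chi(t))\Theta_1$, using the local theory on $[0,2]$:

$$|\Theta_1|_0\lesssim T^6+T^{5-B/100}|\Theta_1|_2.\tag{6.6}$$

For higher derivatives we use the variables $(t,a)$. By (6.1), they give equivalent norms up to order $25$. Put $E=\partial_aX$, so that $|E|\sim1$. Since $g$ is a gradient in physical space, $\partial_yg\cdot E=\partial_ag\cdot\partial_yX$. By (2.2) and (6.2), this reads

$$E\cdot\mathcal D_+\mathcal D_-(\Theta_1E)-\Theta_1E\cdot\mathcal D_+\mathcal D_-E=G.$$

Equivalently,

$$\mathcal D_+\mathcal D_-(|E|\Theta_1)=\Theta_1\,\mathcal D_+\mathcal D_-|E|+G.$$

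The wave operator has constant coefficients, and no derivative of $\Theta_1$ appears on the right. The energy inequality gives $|\Theta_1|_{l+1}\lesssim T(T+|\Theta_1|_l)$ for $l\le24$. Hence $|\Theta_1|_{25}\lesssim T^{26}(1+|\Theta_1|_0)$. With (6.6) and $B$ large, we conclude that $|\partial\Theta|_{24}\lesssim T^{32}$. ∎

*Proof of Theorem 1.1.* Keep $T$ and $K$ fixed, and replace the data by $\epsilon'(U_0,H_0)$ with $0\le\epsilon'\le\epsilon$. All estimates above are uniform in $\epsilon'$. Consider the set of $\epsilon'$ for which the hypotheses of Proposition 6.1 hold.

This set contains $0$. It is closed, because (6.1) and (6.2) bound the Lipschitz norm and keep $\mathcal H_1=b/\rho$ away from zero. It is open by continuous dependence and Proposition 6.1. So it contains $\epsilon$.

By (6.4) and Proposition 4.1, on $[0,T]$ we have

$$w=w^L+w^N+w^R,\qquad |||w^N|||+|||\partial_xw^N|||\lessapprox\epsilon^2,\qquad \sup_{t,y}\|w^R\|_{H^1_x}\le T^{-10},\tag{6.7}$$

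where $w^N=\bar w-\chi_Tw^L$. Lemma 4.3 with $T$ replaced by $t+3$ gives $\|w^L(t)\|_{L^\infty}\lesssim\epsilon\log^C(2+t)$. By (4.2) and (6.7), the same bound holds for $w$. Lemma A.1 gives $\|w\|_{L^2}\lesssim\epsilon$. Finally,

$$(U\pm H)(t,x,y+\eta)=\mathsf Mw^\pm-\big(Z_\pm(y+\eta)-Z_\pm(y)\big)e_1,\qquad \eta=-\int_0^y\partial_x\xi_1\,dy'.\tag{6.8}$$

This proves the two bounds on $(U,H)$.

The linear part of (6.8) is (2.5), and the rest is $O(\|w\|_{L^\infty}\|w\|_{L^2})$ in $L^2$. The data of $w^L$ differ by $O(\epsilon^2)$ from those corresponding to $\epsilon(U_0,H_0)$ under (2.5). The comparison with $(U^L,H^L)$ now follows from (6.7) and conservation of the linear energy. ∎

## 7. Nonlinear damping and depletion

The Sobolev inequality in $s$, applied to $f(s,cs)$ and integrated in $c$, gives

$$t\,\|f(t)\|_{L^2_x}^2\lesssim\int_{t/2}^t\big(\|f(s)\|_{L^2_x}^2+\|Sf(s)\|_{L^2_x}^2\big)\,ds.\tag{7.1}$$

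By the local theory we may assume $t\ge2$.

*Proof of Theorem 1.2.* By (6.8), $|(U_2,H_2)(t,x,y+\eta)|\lesssim|w_2|$. We use the decomposition (6.7), in which $w^R$ is negligible. It suffices to prove the following claim, and to apply it to $w^N$ and, with $T$ replaced by $t+3$, to $\chi_Tw^L$.

*Claim.* Let $f^\pm=\chi_TD_\pm\Xi$ with $\Xi$ real and solenoidal, and let $|||f|||+|||\partial_xf|||\le1$. Then $\|f_2(t)\|_{L^2}\lesssim L^2t^{-1/2}$ for $2\le t\le T$. Without critical points, also $\|f_2(t)\|_{L^\infty}\lesssim L^2/t$.

By the constraint, $f_2^\pm(\cdot,y)$ is a sum of two terms of the form

$$h=\int_0^y\varkappa(y,y')\,\partial_xf_1^\alpha(\cdot,y')\,dy',$$

with $\varkappa$ bounded. Put $Z=Z_{-\alpha}$. Lemma 4.2, evaluated at frequency zero, gives

$$\|h\|_{L^2_{t,x}}^2+\|Sh\|_{L^2_{t,x}}^2\lesssim\iint\frac{L^2\,dy'dy''}{\gamma+|Z(y')-Z(y'')|}\lesssim L^4.$$

In the last step we used that the image of Lebesgue measure under $Z$ has density $\lesssim1+\sum_i|c-c_i|^{-1/2}$, where the $c_i$ are the critical values. The first bound follows from (7.1).

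If $Z'$ does not vanish, then $|k|\int_0^1\mu(\tau+kZ)^{-1}dy'\lesssim L\langle k\rangle$. Since $\widetilde{Sh}=-(2+\zeta\cdot\nabla_\zeta)\tilde h$, we obtain

$$|\tilde h|+|\zeta\cdot\nabla_\zeta\tilde h|\lesssim L\langle\zeta\rangle^{-3}.$$

Invert the transform in polar coordinates and integrate by parts once in the radius:

$$|h(t,x)|\lesssim L\int_0^{2\pi}\langle t\cos\vartheta+x\sin\vartheta\rangle^{-1}d\vartheta\lesssim L^2/t.\qquad∎$$

*Proof of Theorem 1.3.* By (2.1), the quantity to be estimated is $w_1^\mp/\rho$ at $y_0$. By (4.2), (6.7) and the continuity of $w$ and $w^L$ in $y$, it suffices to treat $f=(w^L)_1^\mp(\cdot,\cdot,y_0)$.

Replace $T$ by $t+3$ and put $c_0=Z_\pm(y_0)$. By (2.7),

$$\hat f(s,k)=\frac1{2\pi i}\oint e^{-ikcs}\frac{(Qv_1)(y_0)}{c-c_0}\,dc.$$

The formula for $Sf$ has $-(1+k\partial_k)v_1$ in place of $v_1$. The function $k\partial_k\psi$ solves (2.6) with source $k\partial_kN+(0,N_2-2Qv_2)$. By (3.2) and (3.3), both integrands are therefore $O(\epsilon L^C\langle k\rangle^{-1}|c-c_0|^{-1/2})$ on the contour (4.4), for $0\le s\le T$.

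Use Plancherel's theorem on the horizontal sides when $|k|\ge\gamma$, and the trivial bound in all other cases. This gives

$$\int_0^T\big(|\hat f|^2+|\widehat{Sf}|^2\big)\,ds\lesssim\frac{\epsilon^2L^C}{\langle k\rangle^2(\gamma+|k|)}.$$

Integrate in $k$ and apply (7.1). ∎

*Proof of Theorem 1.4.* Let $h=\epsilon^{-\delta/2}/t\le\epsilon^{\delta/2}$. The zeros of $Z_\pm'$ are simple, so

$$\int_0^{1-h}\frac{dy}{\gamma+|Z_\pm(y+h)-Z_\pm(y)|}\lesssim\frac Lh.$$

Also $|\int_0^t\!\int f\,dx\,ds|\lesssim L\|f\|_*$. Lemma 4.2 therefore gives

$$\Big|\int_0^{1-h}\!\!\int_0^t\!\!\int\bar w^\pm(s,x,y+h)\cdot\bar w^\pm(s,x,y)\,dx\,ds\,dy\Big|\lessapprox\frac{\epsilon^2}h=\epsilon^{2+\delta/2}\,t.$$

By (6.7) the same holds for $w$. On the other hand, $\|w(s)\|_{L^2}\gtrsim\epsilon$ by Lemma A.1. Hence

$$h^2\int_0^t\|\partial_yw\|_{L^2}^2\,ds\ge\int_0^t\!\!\int_0^{1-h}\|w(s,\cdot,y+h)-w(s,\cdot,y)\|_{L^2_x}^2\,dy\,ds\gtrsim\epsilon^2t.$$

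The map $w\mapsto(\mathsf Mw^+,\mathsf Mw^-)$ is close to the identity. So (6.8) gives $\|\partial_yw\|_{L^2}\lesssim\|\nabla(U,H)\|_{L^2}+\epsilon$. For solenoidal fields in the channel, $\|\nabla(U,H)\|_{L^2}=\|(\omega,j)\|_{L^2}$. The mean in the theorem is therefore $\gtrsim\epsilon/h=\epsilon^{1+\delta/2}t$, which proves it for small $\epsilon$. ∎

## Appendix A. Energy estimates along the field lines

In this appendix, derivatives of $X$ are taken in the variables $(t,a,y)$, with $\partial=(\partial_t,\partial_a)$ and $\nabla=(\partial_a,\partial_y)$.

**Lemma A.1.** *Assume the first bound in (6.1). Then $\|w(t)\|_{L^2}\sim\|w(0)\|_{L^2}$. If also $\|\nabla\partial^IX\|_{L^\infty}\le\Lambda$ for $|I|\le22$, where $\Lambda\ge1$, then $\|w\|_{40}\lesssim(T\Lambda)^C$.*

*Proof.* Put $Y=X-(a,y)$ and $J=\nabla X$. Define $\{f,f'\}=\partial_af\,\partial_yf'-\partial_yf\,\partial_af'$ and the symmetric form

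$$[F,G]=\{F_1,G_2\}+\{G_1,F_2\}.$$

Then $[F,X]=\operatorname{div}(J^{-1}F)$ and $[X,X]=2$. The operators $\partial$ and $\mathcal D_\pm$ satisfy the Leibniz rule for this form. So (2.2) gives

$$[\partial_tX,X]=0,\qquad [z^\pm,X]=0,\qquad [g,X]=[z^+,z^-],\qquad J^Tg=\nabla(\mathcal P\circ X).\tag{A.1}$$

By the first and last identities, $\int\partial_tY\cdot g=0$. Hence $\int|\partial_tY|^2+(b^2-u^2)|\partial_aY|^2$ is conserved. This proves the first assertion.

Let $\|\cdot\|_{-1}$ be the norm dual to $\|\nabla\varphi\|_{L^2}$ on $C_c^\infty(\Omega)$. If $F_2=G_2=0$ on the walls, integration by parts gives

$$\|[F,G]\|_{-1}\lesssim\|F\|_{L^2}\|\nabla G\|_{L^\infty}.\tag{A.2}$$

Define $e_{-1}=f_{-1}=0$ and

$$e_l^2=\sum_{\pm,\,|I|\le l}\|\partial^I\mathcal D_\pm Y\|_{L^2}^2,\qquad f_l^2=\sum_{|I|\le l}\|\partial^Ig\|_{L^2}^2.$$

Then $e_l$ controls $\partial^IY$ for $1\le|I|\le l+1$.

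Let $|I|=l\le40$. Apply $\partial^I$ to the middle identities in (A.1). In each remaining term, use (A.2) with the gradient on a factor that receives the fewest derivatives. We obtain

$$\|[\partial^Iz^\pm,X]\|_{-1}\lesssim\Lambda e_{l-1},\qquad \|[\partial^Ig,X]\|_{-1}\lesssim\Lambda(e_l+f_{l-1}).\tag{A.3}$$

For $l=0$ we also used that the form vanishes on a pair of horizontal fields.

Next apply $\partial^I$ to the last identity in (A.1). In the terms with $|I_1|>20$, write

$$(\nabla\partial^{I_1}Y)^T\partial^{I_2}g=\nabla(\partial^{I_1}Y\cdot\partial^{I_2}g)-(\nabla\partial^{I_2}g)^T\partial^{I_1}Y.$$

This is Alinhac's good unknown [Al]. It gives

$$J^T\partial^Ig=\nabla\varphi+r,\qquad \|r\|_{L^2}\lesssim\Lambda(e_{l-1}+f_{l-1}).$$

Gradients of functions in $C_c^\infty(\Omega)$ are dense among the $L^2$ gradients. So for any $F$ tangent to the walls,

$$\Big|\int F\cdot\partial^Ig\Big|\lesssim\Lambda\|[F,X]\|_{-1}(f_l+e_{l-1})+\Lambda^2\|F\|_{L^2}(e_{l-1}+f_{l-1}).\tag{A.4}$$

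Taking $F=\partial^Ig$ and using (A.3) gives $f_l\lesssim\Lambda^2(e_l+f_{l-1})$. By induction, $f_l\lesssim\Lambda^Ce_l$.

For $l\ge1$, take $F=\partial^Iz^\pm$ in (A.4) and use $\mathcal D_\mp\partial^Iz^\pm=-\partial^Ig$:

$$\Big|\frac d{dt}\|\partial^Iz^\pm\|_{L^2}^2\Big|\lesssim\Lambda^Ce_{l-1}e_l.$$

We have $e_0\lesssim1$ by the conservation law and $e_l(0)\lesssim1$ by the local theory. Induction gives $e_{40}\lesssim(T\Lambda)^C$ on $[0,T]$.

Finally, return to the variables $(t,x)$. Each product in the chain rule has at most one factor with more than $20$ derivatives on $\partial Y$, and (6.1) bounds the other factors. ∎
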